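\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\re}{Re}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\gen}{\mathcal{G}_{\mathcal{K}}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\title[Profinite rigidity of towers of curves]{Profinite rigidity of K\"ahler groups: Kodaira fibrations and towers of curves}
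\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hughes, Llosa Isenrich, Py, Stover, and Vidussi proved that products of surface groups are recognised amongst residually finite K\"ahler groups by their profinite completion. This paper passes from products to families of curves with arbitrary monodromy. A residually finite K\"ahler group with the same profinite completion as a Kodaira fibration group is itself a Kodaira fibration group. There are only finitely many possibilities for it, but their number can be arbitrarily large. In any dimension, an aspherical compact K\"ahler manifold with residually finite fundamental group is a tower of smooth families of hyperbolic curves as soon as it has the dimension and the algebraic fundamental group of one. The main tool produces a map to the unit disc from the Hodge theory of finite covers.
\end{abstract}

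\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, manifolds are connected, $\Pi_g$ is the fundamental group of a closed oriented surface of genus $g\ge2$, and $\wh G$ is the profinite completion of a group $G$. A \emph{tower} of type $(g_1,\dots,g_r)$ is a compact complex manifold $Y$ with holomorphic submersions
\[
Y=Y_r\longrightarrow Y_{r-1}\longrightarrow\cdots\longrightarrow Y_0=\{\mathrm{pt}\},
\]
where the fibres of $Y_j\to Y_{j-1}$ are curves of genus $g_j\ge 2$. Towers are also known as proper hyperbolic polycurves. The simplest ones are products of curves, and a \emph{Kodaira fibration} is a two-dimensional tower that is not isotrivial. This paper is about the following problem.

\begin{question}\label{q:main}
Let $X$ be a compact K\"ahler manifold with the algebraic fundamental group of a tower, and suppose that $\pi_1(X)$ is residually finite.
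\begin{itemize}
\item Is $\pi_1(X)$ the fundamental group of a tower? If so, how many possibilities are there for it?
\item If $X$ is aspherical, is it a tower?
\end{itemize}
\end{question}

For products of curves, Hughes, Llosa Isenrich, Py, Stover, and Vidussi showed that both answers are positive and that there is just one possible group \cite[Thm.~A]{HLPSV}. For Kodaira fibrations they obtained a conditional result \cite[Prop.~8.2]{HLPSV}. It assumes a positive answer to an open question on normal subgroups of K\"ahler groups, and even then it gives a Kodaira fibration only when $X$ is aspherical. Later work shows that cohomology jump loci of K\"ahler groups are profinite invariants up to isogeny \cite{Suc}, while being K\"ahler is not a profinite invariant \cite{DHZ}. To our knowledge, the case of Kodaira fibrations has remained open.

A \emph{profinite polysurface group} of type $(g_1,\dots,g_r)$ and length $r$ is a profinite group $P$ with a series of closed normal subgroups $P=P_0>\dots>P_r=1$ such that $P_{j-1}/P_j\cong\wh\Pi_{g_j}$. The algebraic fundamental group of a tower is an example, but $P$ is not assumed to arise in this way. The first main result allows an arbitrary extension as one of the factors of a product.

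\begin{thmx}\label{A}
Let $X$ be a compact K\"ahler manifold such that
\[
\wh{\pi_1(X)}\cong P\times\wh\Pi_{h_1}\times\dots\times\wh\Pi_{h_s},
\]
where $s\ge0$ and $P$ is a profinite polysurface group of length at most $2$. Then there are a tower $Y$ of the same type as $P$, curves $C_i$ of genus $h_i$, and a holomorphic map
\[
X\longrightarrow Y\times C_1\times\dots\times C_s
\]
that identifies the fundamental group of the target with the largest residually finite quotient of $\pi_1(X)$. If $\pi_1(X)$ is residually finite and $X$ is aspherical, this map is a biholomorphism.
\end{thmx}

The case $P=1$ contains \cite[Thm.~A]{HLPSV}. Passing to the residually finite quotient is unavoidable, because Hu and Wu recently constructed infinite K\"ahler groups with trivial profinite completion \cite{HW}. The second main result concerns towers of any length.

\begin{thmx}\label{B}
Let $X$ be a compact K\"ahler manifold such that $P=\wh{\pi_1(X)}$ is a profinite polysurface group of length $r$. Suppose that either
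\begin{enumerate}
\item $X$ is aspherical, $\pi_1(X)$ is residually finite, and $\dim_\CC X\ge r$; or
\item the natural map $H^*(P;\FF_p)\to H^*(X;\FF_p)$ is bijective for every prime $p$.
\end{enumerate}
Then $X$ is a tower of the same type as $P$.
\end{thmx}

Part (2) assumes neither asphericity nor residual finiteness. It shows that being a tower is determined by the profinite homotopy type. The corresponding statement for aspherical surfaces and the \emph{discrete} fundamental group is in \cite{Kap,Kot}. We have not been able to remove the hypothesis on the dimension from (1) when $r\ge3$, so Question~\ref{q:main} is not settled in full; see Section~\ref{sec:questions}.

\subsection*{Genus of a Kodaira fibration group}

As in \cite{HLPSV}, $\gen(G)$ is the set of isomorphism classes of residually finite K\"ahler groups $H$ with $\wh H\cong\wh G$. That paper ends by asking whether this set can be arbitrarily large when $G$ is the fundamental group of a Kodaira fibration.

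\begin{thmx}\label{C}
If $G$ is the fundamental group of a Kodaira fibration, then $\gen(G)$ is finite and consists of fundamental groups of Kodaira fibrations of the same type. For every $n$ there is such a group $G$ with $|\gen(G)|\ge n$.
\end{thmx}

Thus the uniqueness that holds for products fails for Kodaira fibrations, and no absolute bound can replace it. The finiteness statement holds for all the groups and manifolds obtained in Theorems~\ref{A} and~\ref{B} (Proposition~\ref{prop:bounded}). The examples are Galois conjugates, following Serre \cite{Ser64}. Non-homeomorphic conjugate surfaces isogenous to a product were constructed in \cite{BCG,GJT}.

\subsection*{Fibrations}

By \cite[Thm.~C]{HLPSV}, the profinite completion detects fibrations over hyperbolic curves. Theorem~\ref{A} rests on the fact that it also detects maps onto Kodaira fibrations. For profinite groups, homomorphisms are always continuous and finite generation is meant topologically.

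\begin{thmx}\label{D}
Let $X$ be a compact K\"ahler manifold and $\rho:\wh{\pi_1(X)}\to P$ an epimorphism with finitely generated kernel onto a profinite polysurface group of length at most $2$. Then $\rho$ is induced by a surjective holomorphic map from $X$ to a tower $Y$, followed by an isomorphism $\wh{\pi_1(Y)}\cong P$ respecting the series. The map $\pi_1(X)\to\pi_1(Y)$ is onto.
\end{thmx}

The difficulty is to show that the image in $\pi_1(X)$ of the fundamental group of a fibre $F$ is a surface group, or maps onto one, when only its finite quotients are known. This image need not be K\"ahler a priori, so Gromov's theorem on the first $\ell^2$-Betti number \cite{Gro} does not apply to it. We show instead that, on a suitable infinite cover of $F$, every harmonic function of finite energy has a single-valued conjugate. An argument of Wermer and Hoffman from the theory of function algebras \cite{Wer,Hof} then gives an equivariant holomorphic map to the unit disc $\DD$.

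\subsection*{Outline}

Section~\ref{sec:prelim} contains background on profinite surface groups, Teichm\"uller spaces, and fibre groups. Section~\ref{sec:disc} constructs the map to the disc. Section~\ref{sec:families} uses it to build families of curves and proves Theorem~\ref{D}. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{sec:strong}, and Theorem~\ref{C} in Section~\ref{sec:genus}. Section~\ref{sec:questions} describes what is left open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Profinite surface groups and towers}

The following facts are used freely. An open subgroup of index $n$ in $\wh\Pi_g$ is a profinite surface group with first Betti number $(2g-2)n+2$. Both $\wh\Pi_g$ and its maximal pro-$p$ quotient are torsion free. A finitely generated profinite group is Hopfian and its automorphism group is profinite \cite{RZ}. The map $\Out(\Pi_g)\to\Out(\wh\Pi_g)$ is injective \cite{Grs}. A tower is projective and aspherical, its fundamental group is residually finite and good in the sense of Serre, and the completion of that group is polysurface of the same type.

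The next lemma is well known for normal subgroups \cite{MT}. It implies in particular that $\wh\Pi_g$ has trivial centre.

\begin{lemma}\label{lem:subnormal}
A nontrivial finitely generated closed subnormal subgroup $L$ of $\wh\Pi_g$ is open.
\end{lemma}
\begin{proof}
Suppose that $L$ has infinite index. Some element of $L$ has prime order $q$ in a finite quotient of $\wh\Pi_g$. Hence there are an open subgroup $V$, a prime $p\equiv1 \bmod q$, and a character $\chi:V\to\FF_p^\times$ that is nontrivial on $L'=L\cap V$. The group $L'$ is finitely generated and of infinite index. So it lies in an open subgroup $U\le V$ whose genus $g_U$ is large enough that
\[
\dim H^1(U;\FF_p(\chi))\ge 2g_U-2>\dim H^1(L';\FF_p(\chi)).
\]
A nonzero class in the kernel of restriction defines an affine action of $U$ on $\FF_p$ with no fixed point, in which $L'$ has exactly one fixed point. The property of having exactly one fixed point passes from a subgroup to any group containing it as a normal subgroup. Since $L'$ is subnormal in $U$, this is a contradiction.
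\end{proof}

Three results are quoted from \cite[Cor.~3.3, Lem.~3.4, Lem.~6.2]{HLPSV}. The last is due to Siu.

\begin{lemma}\label{lem:quoted}\hfill
\begin{enumerate}
\item The profinite completion of a cocompact Fuchsian group has no nontrivial finite normal subgroup.
\item If $F$ is compact K\"ahler, every homomorphism $\pi_1(F)\to\wh\Pi_g$ with dense image factors through the map induced by a fibration of $F$ over a hyperbolic orbisurface.
\item A holomorphic map between compact K\"ahler manifolds that induces an isomorphism on integral homology is a biholomorphism.
\end{enumerate}
\end{lemma}

\subsection{Teichm\"uller spaces}\label{subsec:teich}

Let $\Lambda\cong\Pi_g$. Write $\cT$ for the space of conjugacy classes of faithful discrete representations $\sigma:\Lambda\to\Aut(\DD)$, and $\cV$ for the space of pairs $(\sigma,z)$ with $z\in\DD$, modulo $\Aut(\DD)$. Each space has two components, one for each orientation. These are the Teichm\"uller spaces of the closed and of the once-punctured surface, respectively. The group $\Aut(\Lambda)$ acts holomorphically on both spaces by precomposition, and $\cV/\Lambda\to\cT$ is the universal family of marked curves \cite{Bers}. Teichm\"uller spaces are bounded domains, and they are complete for the Carath\'eodory distance \cite{Earle}.

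\begin{lemma}\label{lem:extend}
If $S$ is a nowhere dense analytic subset of a complex manifold $U$, every holomorphic map $U\setminus S\to\cV$ extends holomorphically to $U$.
\end{lemma}
\begin{proof}
We can take $U$ to be a ball. Bounded holomorphic functions extend across $S$, so the map is $1$-Lipschitz for the Carath\'eodory distances of $U$ and of a component of $\cV$. By completeness it extends continuously, and hence holomorphically.
\end{proof}

\subsection{Fibre groups}\label{subsec:fibre}

Let $X$ be a compact K\"ahler manifold, $G=\pi_1(X)$, and $f:X\to B$ a surjective holomorphic map to a projective manifold. Let $B^\circ$ be the set of regular values, and let $X^\circ\to S^\circ\to B^\circ$ be the Stein factorisation of $f$ over $B^\circ$. A \emph{smooth fibre} $F$ will mean a fibre of the bundle $X^\circ\to S^\circ$, so it is connected. Since $\pi_1(X^\circ)\to G$ is onto, the image $N$ of $\pi_1(F)$ in $G$ is a finitely generated normal subgroup that does not depend on $F$. We call it the \emph{fibre group} of $f$, and write $\ol N$ for the closure of its image in $\wh G$.

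Two theorems of Deligne are needed. First, the monodromy of a polarised real variation of Hodge structure on a quasi-projective manifold is semisimple \cite[\S1]{Del87}. Second, if a Zariski open subset of a compact K\"ahler manifold $W$ is the total space of a smooth proper family, then the monodromy invariant classes on a fibre are exactly the restrictions of classes on $W$ \cite[Thm.~4.1.1]{Del71}. The latter is stated there for algebraic varieties. Its proof uses only the hard Lefschetz theorem on the fibres and the mixed Hodge structure of the open subset, both of which are available in the K\"ahler case. For fibrations over curves, a result close to the next lemma appears in Arapura's work \cite{Arp}.

\begin{lemma}\label{lem:hodge}
Let $G'\le G$ have finite index, and let $F'\to F$ be the cover corresponding to $N'=N\cap G'$. Then $H^1(N';\CC)$ is a Hodge substructure of $H^1(F';\CC)$.
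\end{lemma}
\begin{proof}
Replacing $X$ with a finite cover reduces the lemma to the case $G'=G$. Put $d=\dim F$, and let $R$ be the algebra of endomorphisms of $H^1(F)$ that commute with the monodromy of $\pi_1(S^\circ)$. Then $R$ is the invariant part of the K\"unneth summand $H^{2d-1}(F)\otimes H^1(F)$ of $H^{2d}(F\times F)$. Let $W$ be a K\"ahler resolution of the closure of $X^\circ\times_{S^\circ}X^\circ$ in $X\times X$ that leaves this open set unchanged, and let $p_1,p_2:W\to X$ be the projections. By the second theorem above, every element of $R$ comes from a class $\xi\in H^{2d}(W)$, and $R$ is a Hodge substructure of $\operatorname{End}H^1(F)$.

We claim that $R$ preserves $H^1(N)$. Choose the base point of $W$ on the diagonal of $F\times F$. The maps $p_1$ and $p_2$ induce the same homomorphism $\pi_1(W)\to G/N$, since on $X^\circ\times_{S^\circ}X^\circ$ both factor through $\pi_1(S^\circ)$. They therefore lift to proper maps $\wt p_1,\wt p_2:W_N\to X_N$ between the associated $G/N$-covers. The formula
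\[
\alpha\longmapsto (\wt p_2)_*(\wt p_1^{\,*}\alpha\cup\xi)
\]
defines an endomorphism of $H^1(X_N)=H^1(N)$. The map $\wt p_2$ is a submersion over the lift of $F$ to $X_N$, and the preimage of that lift is $F\times F$. Restriction to $F$ thus intertwines this endomorphism with the element of $R$ defined by $\xi$, which proves the claim.

So $H^1(N)$ is invariant under both the monodromy and its commutant. By semisimplicity it is the image of a central idempotent $e\in R$. The circle group defining the Hodge structure acts on $R$ by algebra automorphisms. Being connected, it fixes each of the finitely many central idempotents. Hence it preserves the image of $e$.
\end{proof}

\section{Uniformisation from finite covers}\label{sec:disc}

This section proves the analytic result on which the paper depends. Let $F$ be a compact K\"ahler manifold and $M\to F$ a Galois cover with group $\Lambda$. Let $(\Lambda_k)$ be a descending chain of normal subgroups of finite index $n_k$ with trivial intersection. Write $V_k$ for the space of holomorphic $1$-forms on $F_k=M/\Lambda_k$ that become exact on $M$. In other words,
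\[
V_k=H^{1,0}(F_k)\cap H^1(\Lambda_k;\CC).
\]

\begin{thm}\label{thm:disc}
Put $\beta=\limsup_k 2\dim V_k/n_k$, and suppose that $\beta>0$ and $\beta\ge b_1^{(2)}(\Lambda)$. Then $b_1^{(2)}(\Lambda)=\beta$. Moreover, there are a homomorphism $\sigma:\Lambda\to\Aut(\DD)$ with finite kernel and discrete cocompact image, and a nonconstant $\sigma$-equivariant holomorphic map $M\to\DD$.
\end{thm}

These hypotheses are in force for the rest of the section.

\subsection{Harmonic conjugates}

The first step is a version of Kazhdan's inequality \cite{Kaz}.

\begin{lemma}\label{lem:conjugate}
We have $b_1^{(2)}(\Lambda)=\beta$, and every real harmonic function $h$ on $M$ with $dh\in L^2$ is the real part of a holomorphic function on $M$.
\end{lemma}
\begin{proof}
Let $\cE$ be the Hilbert space of square integrable differentials of complex harmonic functions on $M$. It is isomorphic to the reduced cohomology $\ol H{}^1(\Lambda;\ell^2\Lambda)$, so $\dim_\Lambda\cE=b_1^{(2)}(\Lambda)$; see \cite{CG,BV}. Let $\cE'\subseteq\cE$ be the subspace of holomorphic forms. Holomorphic functions on a K\"ahler manifold are harmonic, so $\cE'$ contains every exact holomorphic $L^2$ form of degree one.

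For a unit vector $v\in T^{1,0}M$, let $b_k(v)$ be the maximum of $|\alpha(v)|^2$ over $\alpha\in V_k$ with $\|\alpha\|_{L^2(F_k)}\le1$. Define $b(v)$ in the same way using the unit ball of $\cE'$. Summing over a unitary frame and integrating over $F$ turns $b_k$ into $\dim V_k/n_k$ and $b$ into $\dim_\Lambda\cE'$.

Every compact subset of $M$ embeds in $F_k$ for large $k$. Hence the $b_k$ are uniformly bounded, and any sequence of extremal forms has a subsequence converging locally uniformly on $M$. The limit is holomorphic, exact, and of norm at most $1$. Thus $\limsup b_k\le b$, and Fatou's lemma gives
\[
\beta\le 2\dim_\Lambda\cE'\le\dim_\Lambda\cE=b_1^{(2)}(\Lambda)\le\beta.
\]
It follows that $\cE$ is the sum of $\cE'$ and its complex conjugate. So $\partial h$ is the differential of a holomorphic function, as required.
\end{proof}

\subsection{The Hardy space}

We recall the construction of Royden's harmonic boundary. Since $b_1^{(2)}(\Lambda)>0$, the group $\Lambda$ is nonamenable \cite{CG}. Therefore $\|w\|_2\le C\|dw\|_2$ for all $w\in W^{1,2}(M)$ \cite{Brooks}. Let $\cR$ be the algebra of bounded Lipschitz functions $M\to\CC$ with differential in $L^2$.

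For real $\phi\in\cR$, the energy has a unique minimiser $h$ on $\phi+W^{1,2}(M)$, and $h$ is harmonic. Truncation at $\pm\|\phi\|_\infty$ preserves this affine space and does not increase energy, so $h$ is bounded. Interior gradient estimates then give $h\in\cR$. The function $h-\phi$ is Lipschitz and square integrable, so it vanishes at infinity. If $\phi$ is a nonconstant truncation of a harmonic function $h_0$ of finite energy, then $\langle dh,dh_0\rangle=\langle d\phi,dh_0\rangle>0$. Thus $\cR$ contains nonconstant harmonic functions.

The closure of the image of $\cR$ in $C_b(M)/C_0(M)$ is $C(\Omega)$ for a compact $\Lambda$-space $\Omega$. By the preceding paragraph and the maximum principle, the harmonic functions in $\cR$ embed isometrically in $C(\Omega)$ as a dense subspace. Evaluating them at $x\in M$ defines a probability measure $m_x$ on $\Omega$. Fix $o\in M$ and put $m=m_o$. By Harnack's inequality, $dm_x/dm$ is bounded above and below, locally uniformly in $x$.

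Let $A$ be the algebra of holomorphic functions in $\cR$, let $H^2$ be its closure in $L^2(m)$, and let $H^2_0\subset H^2$ consist of the elements of mean zero. For $\phi\in H^2$, the formula $\phi(x)=\int\phi\,dm_x$ defines a holomorphic function on $M$. If $\phi,\psi\in H^2$ and one of them is bounded, then approximation by elements of $A$ shows that $\phi\psi\in H^2$ and $(\phi\psi)(x)=\phi(x)\psi(x)$.

\begin{lemma}\label{lem:hardy}\hfill
\begin{enumerate}
\item If $\mu$ is a probability measure on $\Omega$ with $\int\phi\,d\mu=\phi(x)$ for all $\phi\in A$, then $\mu=m_x$.
\item There is an orthogonal decomposition $L^2(m)=H^2\oplus\ol{H^2_0}$, where the bar denotes complex conjugation.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h\in\cR$ be real and harmonic. By Lemma~\ref{lem:conjugate}, $h=\re u$ with $u$ holomorphic. For real $t$ we have $e^{tu}\in A$ and $|e^{tu}|=e^{th}$.

For (1), $\int e^{th}d\mu\ge|\int e^{tu}d\mu|=e^{th(x)}$, with equality at $t=0$. Differentiating at $t=0$ gives $\int h\,d\mu=h(x)$, so $\mu=m_x$.

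For (2), orthogonality holds because $m$ is multiplicative on $A$. Suppose that $u(o)=0$ and put $\phi_t=(e^{tu}-1)/t\in A$. Then $\|\phi_t\|_2^2=t^{-2}\int(e^{2th}-1)\,dm$ stays bounded as $t\to0$, since $\int h\,dm=0$. Hence
\[
2\re\phi_t=(e^{2th}-1)/t-t|\phi_t|^2\longrightarrow 2h\quad\text{in }L^1(m).
\]
A weak limit point of $\phi_t$ in $H^2$ therefore has real part $h$. Such functions $h$ and the constants span a dense subspace of $L^2(m)$.
\end{proof}

\subsection{The map to the disc}

The next argument adapts the proof of the Wermer--Hoffman embedding theorem \cite{Wer,Hof}.

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Choose $x\in M$ with $m_x\ne m$, and let $k$ be the orthogonal projection of $dm_x/dm$ to $H^2$. Then $\langle\phi,k\rangle=\phi(x)$ for $\phi\in H^2$. By Lemma~\ref{lem:hardy}(2), $dm_x/dm=k+\bar k-1$. In particular $k(o)=1$ and $c:=k(x)=\|k\|_2^2>1$. For $\phi\in A$ we have $\int\phi|k|^2dm=\langle\phi k,k\rangle=c\,\phi(x)$. Lemma~\ref{lem:hardy}(1) now gives $|k|^2=c(k+\bar k-1)$, which says that
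\[
Z=\frac{k-c}{\sqrt{c^2-c}}
\]
has modulus $1$ almost everywhere on $\Omega$. Since $Z(x)=0\ne Z(o)$, it defines a nonconstant holomorphic map $Z:M\to\DD$.

Suppose that $\phi\in H^2$ vanishes at $x$. For $\psi\in A$ with $\psi(o)=0$,
\[
\int(\bar k-c)\,\phi\psi\,dm=\phi(x)\psi(x)-c\,\phi(o)\psi(o)=0.
\]
So $\bar Z\phi\in H^2$ by Lemma~\ref{lem:hardy}(2). Iterating, any $\phi\in H^2$ can be written as $\sum_{j<n}a_jZ^j+Z^n\phi_n$ with $\phi_n\in H^2$, and these terms are orthogonal in $L^2(m_x)$. Thus $\sum|a_j|^2\le\int|\phi|^2dm_x$ and the $\phi_n$ are bounded in $H^2$. As $|Z|<1$ on $M$, we get
\[
\phi=\phi^\sharp\circ Z\ \text{ on }M,\qquad \phi^\sharp(z)=\sum a_jz^j.
\]
This identity determines the holomorphic function $\phi^\sharp$ on $\DD$, because $Z(M)$ is open. If $|\phi|\le1$ on $\Omega$, applying it to $\phi^n$ gives $|\phi^\sharp(z)|^n\le(1-|z|^2)^{-1/2}$ for all $n$, and so $|\phi^\sharp|\le1$.

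The group $\Lambda$ acts on $H^2$ by Harnack's inequality. For $\gamma\in\Lambda$ put $\sigma(\gamma)=(Z\circ\gamma)^\sharp$. This is a nonconstant holomorphic map $\DD\to\DD$ satisfying $Z\circ\gamma=\sigma(\gamma)\circ Z$. Uniqueness shows that $\sigma$ is a homomorphism to $\Aut(\DD)$.

Suppose that $\sigma(\gamma_n)\to s$ in $\Aut(\DD)$ for distinct elements $\gamma_n$, and take a nonconstant $\phi\in A$. Then $\phi\circ\gamma_n$ converges locally uniformly to the nonconstant function $\phi^\sharp\circ s\circ Z$. This is impossible, since $d\phi\in L^2$ forces $d(\phi\circ\gamma_n)\to0$ locally in $L^2$. So $\sigma$ has finite kernel and discrete image. Finally, the induced map $F\to\DD/\sigma(\Lambda)$ is open and has compact image. It is therefore onto, and $\sigma(\Lambda)$ is cocompact.
\end{proof}

\section{Profinite recognition of families of curves}\label{sec:families}

This section shows how to add one storey to a tower, first over a point and then over the whole base. The notation $f:X\to B$, $G$, $N$, $\ol N$ of Section~\ref{subsec:fibre} is retained.

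\subsection{A single fibre}

We need a theorem of Ershov and L\"uck \cite{EL}. If $\Lambda$ is finitely generated and $(\Lambda_k)$ is a descending chain of normal subgroups of $p$-power index with trivial intersection, then
\begin{equation}\label{eq:EL}
b_1^{(2)}(\Lambda)\le\lim_k\frac{b_1(\Lambda_k;\FF_p)}{|\Lambda:\Lambda_k|}.
\end{equation}

\begin{prop}\label{prop:fibre}
Let $\rho:\ol N\to K\cong\wh\Pi_g$ be an epimorphism with finitely generated kernel. Then $\rho(N)\cong\Pi_g$, and its inclusion in $K$ induces an isomorphism $\wh{\rho(N)}\cong K$. For each smooth fibre $F$, the homomorphism $\pi_1(F)\to\rho(N)$ is induced by a holomorphic map from $F$ onto a curve of genus $g$.
\end{prop}
\begin{proof}
First note that the kernel $C$ of $\wh N\to\ol N$ is central. Indeed, the conjugation action $G\to\Aut(\wh N)$ extends to $\wh G$, and the composite $\wh N\to\wh G\to\Aut(\wh N)$ is the action by inner automorphisms.

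Fix a prime $p$, and let $\Lambda$ be the image of $N$ in the maximal pro-$p$ quotient $K_p$ of $K$. Choose a descending chain of open normal subgroups $U_k\le K_p$ of index $n_k$ with trivial intersection. Let $\Lambda_k$, $N_k$, and $\ol N_k$ be their preimages in $\Lambda$, $N$, and $\ol N$. Put $\beta=2g-2$. The group $\Lambda_k$ is finitely generated and dense in $U_k$, which maps onto $\ZZ_p^{\beta n_k+2}$. Therefore
\begin{equation}\label{eq:lower}
\beta n_k\le b_1(\Lambda_k)\le b_1(N_k).
\end{equation}

We claim that
\begin{equation}\label{eq:upper}
b_1(\Lambda_k;\FF_p)\le b_1(N_k;\FF_p)\le\beta n_k+o(n_k).
\end{equation}
Since $\ker\rho$ is finitely generated, $\dim H_1(\ol N_k;\FF_p)\le\beta n_k+O(1)$. So it suffices to bound the image $C_k$ of $C$ in $H_1(N_k;\FF_p)$. If $N$ has $l$ generators, then $C_k$ is a subquotient of $\FF_p[N/N_k]^l$ on which $N$ acts trivially. Fix $\gamma\in N$ with nontrivial image in $\Lambda$. Its order $q_k$ in $N/N_k$ tends to infinity, because $K_p$ is torsion free. As a module over the principal ideal domain $\FF_p[t]$, with $t$ acting as $\gamma$, the space $\FF_p[N/N_k]^l$ is generated by $ln_k/q_k$ elements. The same is then true of every subquotient. Hence $\dim C_k\le ln_k/q_k$, which proves \eqref{eq:upper}.

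Each $N_k$ is the intersection of $N$ with a finite index subgroup of $G$. By Lemma~\ref{lem:hodge} and \eqref{eq:lower}, $H^1(N_k;\CC)\cap H^{1,0}(F_k)$ has dimension at least $\beta n_k/2$. By \eqref{eq:lower} and \eqref{eq:upper}, $H^1(\Lambda_k;\CC)$ has codimension $o(n_k)$ in $H^1(N_k;\CC)$. Thus $2\dim V_k/n_k\to\beta$ in the notation of Section~\ref{sec:disc}, while $b_1^{(2)}(\Lambda)\le\beta$ by \eqref{eq:EL}. Theorem~\ref{thm:disc} applies. As $\Lambda$ is torsion free, it gives a holomorphic map from $F$ onto a curve with fundamental group $\Lambda$. This curve has genus $g$ because $b_1^{(2)}(\Lambda)=2g-2$.

It remains to compare $\Lambda$ with $\rho(N)$. Since $\wh\Lambda$ has trivial centre, $\wh N\to\wh\Lambda$ factors through $\ol N$. The image of $\ker\rho$ in $\wh\Lambda$ is finitely generated and normal, and it dies in the infinite quotient $K_p$. It is trivial by Lemma~\ref{lem:subnormal}. We obtain an epimorphism $K\to\wh\Lambda$ compatible with the maps from $N$, and it is an isomorphism by the Hopf property.
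\end{proof}

\subsection{Constructing the family}

\begin{thm}\label{thm:step}
Let $B$ be a tower, possibly a point, and let $f:X\to B$ be surjective, holomorphic, and surjective on fundamental groups. Suppose that $\wh f_*$ factors as
\[
\wh G\overset{\rho}{\longrightarrow}P\longrightarrow\wh{\pi_1(B)},
\]
where $\rho$ is onto and the second map has kernel $K\cong\wh\Pi_g$. Assume that $\rho(N)\neq1$ and that $\ol N\cap\ker\rho$ is finitely generated. Then $f$ lifts to a surjective holomorphic map $X\to Y$, where $Y\to B$ is a smooth family of curves of genus $g$. This map identifies $\pi_1(Y)$ with $\rho(G)$, and $\wh{\pi_1(Y)}$ with $P$.
\end{thm}
\begin{proof}
\emph{The group.} Put $\Gamma=\rho(G)$, $\Lambda=\rho(N)$, and $\Pi=\Gamma\cap K$. Then $\Gamma/\Pi=\pi_1(B)$, and $\Pi$ is dense in $K$ by right exactness of profinite completion. The subgroup $K'=\rho(\ol N)$ is open in $K$ by Lemma~\ref{lem:subnormal}. So Proposition~\ref{prop:fibre} shows that $\Lambda$ is a surface group with completion $K'$.

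An element of $\Gamma\cap K'$ induces an automorphism of $\Lambda$ that becomes inner on $\wh\Lambda$, and hence is inner. Since $K'$ has trivial centre, $\Gamma\cap K'=\Lambda$. Thus $\Pi/\Lambda=K/K'$ is finite. It follows that $\wh\Pi=K$, and then that $\wh\Gamma=P$.

\emph{The classifying map.} Let $\wt X\to X$ be the cover with group $\Gamma$, and let $\wt f:\wt X\to\wt B$ lift $f$ to the universal cover of $B$. Take $\cT$ and $\cV$ as in Section~\ref{subsec:teich}, with $\Gamma$ acting through $\Aut(\Lambda)$.

For a smooth fibre $F$, Proposition~\ref{prop:fibre} gives a holomorphic map $F\to D$ to a curve that induces $\pi_1(F)\to\Lambda$. This map is canonical. Indeed, integrating the forms in $H^{1,0}(F)\cap H^1(\Lambda;\CC)$ gives a map $a$ from $F$ to a torus, namely the Jacobian of $D$, and $D$ is the image of $a$. Now let $x\in\wt X$ lie over $F$, and let $M_x$ be the component through $x$ of the preimage of $F$. Lifting $F\to D$ gives a representation $\sigma_x:\Lambda\to\Aut(\DD)$ and an equivariant map $Z_x:M_x\to\DD$, well defined up to $\Aut(\DD)$. Then $\psi(x)=[\sigma_x,Z_x(x)]\in\cV$ is a $\Gamma$-equivariant map defined on the preimage of $X^\circ$.

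Over a small polydisc $O\subset S^\circ$ with a holomorphic section, the maps $a$ fit together to give a holomorphic map to a family of tori over $O$. Its image is analytic by the proper mapping theorem. Outside a nowhere dense analytic subset of $O$, this image is flat with reduced fibres, so it is a smooth family of marked curves. There $\psi$ is holomorphic, by the universal property of $\cV/\Lambda\to\cT$. Apply Lemma~\ref{lem:extend}, first over each $O$ and then over $X\setminus X^\circ$. This gives a $\Gamma$-equivariant holomorphic map $\wt X\to\cV$ that agrees with $\psi$ on a dense open set. We rename it $\psi$, and write $\tau:\wt X/\Lambda\to\cT$ for its projection.

\emph{Descent to the base.} The map $\wt X/\Lambda\to\wt B$ is proper because $\Pi/\Lambda$ is finite. So the image $W$ of $(\wt f,\tau)$ is an irreducible analytic subset of $\wt B\times\cT$. It is finite over $\wt B$, since compact analytic subsets of $\cT$ are finite. Consider
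\[
\delta(t,t')=\sup\{|\phi(t)-\phi(t')| : \phi:\cT\to\DD\text{ holomorphic}\}.
\]
This function is continuous, plurisubharmonic, and $\Gamma$-invariant, and it vanishes only on the diagonal.

The group $\Gamma$ acts cocompactly on $W\times_{\wt B}W$. Hence the irreducible components of this space form finitely many orbits, and the stabiliser of each acts cocompactly on it. By the maximum principle $\delta$ is constant on each component, so it takes finitely many values. Distinct points in a fibre of $W\to\wt B$ are therefore uniformly separated, and this map is locally injective. It is also open and proper, so it is a covering. As $\wt B$ is simply connected, $W$ is the graph of an equivariant holomorphic map $\wt B\to\cT$.

Let $\wt Y=\wt B\times_\cT\cV$, a simply connected manifold. The group $\Gamma$ acts properly on it, because $\Lambda$ acts properly on $\cV$ and $\Gamma/\Lambda$ acts properly on $\wt B$. The action is free because $P$ is torsion free. Then $Y=\wt Y/\Gamma\to B$ is a submersion with fibres $\DD/\Pi$ of genus $g$. The map $(\wt f,\psi)$ descends to $X\to Y$ and induces $G\to\Gamma$. Its image contains every fibre over $B^\circ$, so it is onto.
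\end{proof}

\subsection{Proving Theorem~\ref{D}}\label{subsec:D}

\begin{proof}[Proof of Theorem~\ref{D}]
We can assume that $P\ne1$. Apply Theorem~\ref{thm:step} over a point to $\wh G\to P/P_1$, whose kernel $\rho^{-1}(P_1)$ is finitely generated. This gives a map $f:X\to B$ onto a curve and settles the case of length $1$.

Let $N$ be the fibre group of $f$. Then $\Sigma=G/N$ is the orbifold fundamental group of the base of the Stein factorisation of $f$. It maps onto $\pi_1(B)$, so it is a cocompact Fuchsian group. The kernel of $\wh\Sigma\to\wh{\pi_1(B)}$ is finitely generated and of infinite index. It is finite by Lemma~\ref{lem:subnormal} applied to an open surface subgroup, and then trivial by Lemma~\ref{lem:quoted}(1). Thus $\Sigma=\pi_1(B)$. In particular $f$ has connected fibres, $N=\ker f_*$, and $\ol N=\rho^{-1}(P_1)$. If $P$ has length $2$, then $f$ and $\rho$ satisfy the hypotheses of Theorem~\ref{thm:step}, which completes the proof.
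\end{proof}

\section{Strong rigidity for towers}\label{sec:strong}

This section proves Theorems~\ref{A} and~\ref{B}. We use the standard fact that a surjective holomorphic map of compact complex manifolds has image of finite index on fundamental groups.

\subsection{Products with a Kodaira fibration}

\begin{proof}[Proof of Theorem~\ref{A}]
Apply Theorem~\ref{D} to the projection of $\wh G$ onto each factor. This gives maps $h:X\to Y$ and $q_i:X\to C_i$ whose product $\Theta$ induces an isomorphism on profinite completions. We must show that $\Theta$ is surjective on fundamental groups. The assertion about aspherical $X$ then follows from Lemma~\ref{lem:quoted}(3).

We first show that $G$ surjects onto every pair of factors. Let $q:X\to C$ be one of the $q_i$. By Section~\ref{subsec:D}, $\ker q_*$ is the fibre group $N$ of $q$. Its image in any other factor is finitely generated, normal, and profinitely dense. If that factor is a surface group, the image has finite index and so is everything.

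Now suppose that $\dim Y=2$, and put $Q=\pi_1(Y)/h_*(N)$. The group $Q$ has no nontrivial finite quotient, so it is enough to show that it is finite. Note that $G\to Q$ also factors through $\pi_1(C)$. If a smooth fibre of $q$ maps onto $Y$, we are done. Otherwise the smooth fibres map onto curves, which cover an open subset of $Y$. Only countably many irreducible curves on $Y$ have negative self-intersection, so one of these images $A$ has $A^2\ge0$. The fundamental group of the normalisation of $A$ has finite image in $Q$. If some component $V$ of $h^{-1}(A)$ dominates $C$, then the image in $Q$ of the fundamental group of a resolution of $V$ is both finite and of finite index, and again we are done.

In the remaining case, $h^*A$ is a nonzero effective divisor supported on fibres of $q$. If $\omega$ is a K\"ahler class and $n=\dim X$, then $(h^*A)^2\cdot\omega^{n-2}\ge0$. By the Hodge index theorem, $h^*A$ is cohomologous to a multiple of a fibre of $q$. So $\Theta^*$ is not injective on $H^2(\,\cdot\,;\RR)$. On the other hand, the target of $\Theta$ is aspherical with good fundamental group, and the maps
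\[
H^2(\wh G;\FF_p)\longrightarrow H^2(G;\FF_p)\longrightarrow H^2(X;\FF_p)
\]
are always injective \cite[I.2.6]{SerGal}. Thus $\Theta^*$ is injective on $H^2(\,\cdot\,;\FF_p)$ for all $p$, a contradiction.

We finish with a commutator argument familiar from \cite{BHMS}. Suppose that $H\le Q_0\times\dots\times Q_s$ surjects onto all pairs, where $s\ge1$. Given $x_1,\dots,x_s\in Q_0$, choose $y_j\in H$ with coordinate $x_j$ in $Q_0$ and trivial coordinate in $Q_j$. Then
\[
[y_1,\dots,y_s]=([x_1,\dots,x_s],1,\dots,1).
\]
By symmetry, $H$ contains a term of the lower central series of the product. Subgroups of finitely generated nilpotent groups are separable, so $\Theta_*(G)$ is closed in the profinite topology. It is also dense, and therefore it is the whole group.
\end{proof}

\subsection{Towers of any length}

Call a homomorphism $\pi_1(F)\to P$ \emph{large} if it is nontrivial on the fundamental group of every compact complex submanifold of $F$ of positive dimension.

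\begin{lemma}\label{lem:dimension}
Let $F$ be compact K\"ahler and let $\pi_1(F)\to P$ be a large homomorphism to a profinite polysurface group of length $r$. Suppose that the closure $L$ of its image is subnormal. Then $\dim F\le r$, and if equality holds then $L$ is open.
\end{lemma}
\begin{proof}
We use induction on $r$, the case $r=0$ being clear. If $L\le P_1$, then $\dim F\le r-1$. Otherwise the image of $L$ in $P/P_1$ is open by Lemma~\ref{lem:subnormal}. Lemma~\ref{lem:quoted}(2) then gives a fibration of $F$ over a curve with a smooth fibre $F'$ such that $\pi_1(F')$ maps into $P_1$. The closure $L'$ of the image of $\pi_1(F')$ is normal in $L$, hence subnormal in $P_1$. By induction, $\dim F-1\le r-1$. If equality holds then $L'$ is open in $P_1$, so $L$ is open in $P$.
\end{proof}

\begin{thm}\label{thm:large}
Let $X$ be a compact K\"ahler manifold such that $P=\wh{\pi_1(X)}$ is a profinite polysurface group of length $r$ and $\pi_1(X)\to P$ is large. Then $\dim X\le r$. If equality holds, there is a holomorphic map from $X$ onto a tower of the same type as $P$ that is surjective on fundamental groups and bijective on their profinite completions.
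\end{thm}
\begin{proof}
The inequality is Lemma~\ref{lem:dimension}, so let $\dim X=r$. Suppose that, for some $j<r$, the map $P\to P/P_j$ is induced by a surjective holomorphic map from $X$ to a tower $Y_j$ that is surjective on fundamental groups. This holds for $j=0$. The smooth fibres have dimension $r-j$, which is the length of $P_j$. By Lemma~\ref{lem:dimension}, the closure $\ol N$ of the fibre group is open in $P_j$. Hence $\ol N$ has nontrivial image in $P_j/P_{j+1}$, and $\ol N\cap P_{j+1}$ is finitely generated. Theorem~\ref{thm:step}, applied to $P\to P/P_{j+1}$, gives $X\to Y_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $V\subseteq X$ be a compact complex submanifold of positive dimension. Its class has infinite order in $H_*(X;\ZZ)$, because $X$ is K\"ahler. Suppose that $\pi_1(V)$ has trivial image in $P$. In case (1), $V$ lifts to the contractible universal cover of $X$. In case (2), the class of $V$ vanishes modulo every prime. Both conclusions are impossible, so $\pi_1(X)\to P$ is large.

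In case (2) we also have $\dim X\ge r$, since $H^{2r}(P;\FF_2)\ne0$ by the Hochschild--Serre spectral sequence. So in both cases Theorem~\ref{thm:large} gives a map $X\to Y$ to a tower. In case (1) it is a homotopy equivalence. In case (2) it is an isomorphism on $H^*(\,\cdot\,;\FF_p)$ for every $p$, because $Y$ is aspherical and $\pi_1(Y)$ is good. It is then an isomorphism on integral homology. Lemma~\ref{lem:quoted}(3) finishes the proof.
\end{proof}

\section{The genus of a Kodaira fibration group}\label{sec:genus}

\subsection{Finiteness}

The following is a form of the uniform Shafarevich conjecture. For $r=2$ it goes back to Caporaso \cite{Cap}, and much more general bounds are proved in \cite{KL}. We recall the standard argument.

\begin{prop}\label{prop:bounded}
There are only finitely many diffeomorphism classes of towers of a given type.
\end{prop}
\begin{proof}
By Ehresmann's theorem, it suffices to show that they all occur as fibres of one smooth projective morphism over a scheme of finite type. Assume inductively that this holds for the bases $B$, of dimension $d\ge1$.

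Let $\mathcal M$ be the fine moduli space of curves of genus $g$ with level $3$ structure. A power of the determinant $\lambda$ of the Hodge bundle embeds $\mathcal M$ in a projective space. A smooth family $Y\to B$ of genus $g$ amounts to an $\mathrm{Sp}_{2g}(\FF_3)$-torsor $B'\to B$ and an equivariant morphism $u:B'\to\mathcal M$. The torsors form a family of finite type, on which we fix a relatively very ample class $H$. The complete intersection curves $C\subset B'$ cut out by $H$ have bounded genus. So Arakelov's inequality $\deg(u^*\lambda|_C)\le g\,(g(C)-1)$ bounds $u^*\lambda\cdot H^{d-1}$; see \cite{Ark,Del87}. As $u^*\lambda$ is nef, the Khovanskii--Teissier inequalities bound all the numbers $(u^*\lambda)^i\cdot H^{d-i}$, and hence the degree of the graph of $u$. The maps $u$ therefore lie in a part of finite type of the relative scheme of morphisms, where equivariance is a closed condition.
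\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{C}]
Let $G$ be the fundamental group of a Kodaira fibration of type $(b,g)$, and let $H\in\gen(G)$. By Theorem~\ref{D}, $H=\pi_1(Y)$ for a tower $Y$ of type $(b,g)$, and the isomorphism $\wh H\cong\wh G$ respects the series. A smooth family over a compact curve is isotrivial exactly when its monodromy is finite. Since $\Out(\Pi_g)\to\Out(\wh\Pi_g)$ is injective, this is detected by the outer action of $\wh\Pi_b$ on $\wh\Pi_g$. Hence $Y$ is a Kodaira fibration. Finiteness follows from Proposition~\ref{prop:bounded}.
\end{proof}

\subsection{Examples with large genus}

The examples come from twisting a fixed Kodaira fibration by a torsor. Their topology then compares two roots of unity: a rotation angle on the fibre and a Weil pairing on the base.

\begin{proof}[Proof of the second assertion of Theorem~\ref{C}]
Fix an odd prime $p$, and put $\zeta=e^{2\pi i/p}$ and $\Phi=\mu_p\times\mu_p$.

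\emph{Construction.} There is a Kodaira fibration $\mathcal C\to B_0$ with three disjoint sections $s_1,s_2,s_3$. To obtain one, start from a Kodaira fibration with a section, pass to an \'etale cover of degree at least $3$ on the fibres, and split the preimage of the section by a base change. The line bundles $\mathcal O(s_1-s_3)$ and $\mathcal O(s_2-s_3)$ have degree zero on the fibres, so they have $p$th roots after a further finite base change.

These roots define a $\Phi$-cover $Y_0\to\mathcal C$ branched along the sections, and $Y_0\to B_0$ is again a Kodaira fibration. Let $D$ be a fibre and $g$ its genus. The elements of $\Phi$ that rotate $D$ through $2\pi/p$ at the points over $s_1,s_2,s_3$ are
\[
e_1=(\zeta,1),\qquad e_2=(1,\zeta),\qquad e_3=(e_1e_2)^{-1}.
\]
After an \'etale base change, the monodromy group $\Gamma_0$ of $Y_0$ acts trivially on $H^1(D;\FF_3)$. It is then torsion free, and it commutes with $\Phi$.

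Let $E$ be an elliptic curve and $\iota:\Phi\to E[p]$ an isomorphism. Choose very ample line bundles $A_1$ on $B_0$ and $A_2$ on $E$, with $d=\deg A_1$ prime to $p$ and $\deg A_2$ divisible by $p$. Let $B\subset B_0\times E$ be a smooth member of $|A_1\boxtimes A_2|$, where $d$ is so large that $B$ has genus $b>g$. Pulling back multiplication by $p$ on $E$ gives a $\Phi$-torsor $B'\to B$. Define
\[
Y=(Y_0\times_{B_0}B')/\Phi\longrightarrow B.
\]
By the Lefschetz theorem, $\pi_1(B)$ surjects onto $\pi_1(B_0)\times\pi_1(E)$. So $Y$ is a Kodaira fibration whose monodromy is the composite epimorphism
\[
\pi_1(B)\longrightarrow\pi_1(B_0)\times\pi_1(E)\longrightarrow\Gamma_0\times\Phi.
\]

\emph{An invariant of $\pi_1(Y)$.} The fibre subgroup $\Pi$ is the only normal subgroup of $\pi_1(Y)$ isomorphic to $\Pi_g$ with quotient isomorphic to $\Pi_b$. Indeed, any such subgroup has trivial image in the quotient by any other, because nontrivial normal subgroups of $\Pi_b$ need at least $2b>2g$ generators. So $\pi_1(Y)$ determines the monodromy group $\Gamma_0\times\Phi\le\Out(\Pi)$, and it determines $\Phi$ as the set of torsion elements of this group.

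The preimage of $\Phi$ in $\Aut(\Pi)$ is the Fuchsian group of the orbifold $D/\Phi$. Isomorphisms of cocompact Fuchsian groups are induced by homeomorphisms of $\DD$ \cite{Mac}. Thus $e_1,e_2,e_3$ are determined up to order and simultaneous inversion. In particular, the generator $e_1\wedge e_2$ of $H_2(\Phi;\ZZ)=\bigwedge^2\Phi$ is determined up to sign.

Choose a retraction $\Gamma_0\times\Phi\to\Phi$. The resulting map $\pi_1(B)\to\Phi$ sends the fundamental class to $a\cdot e_1\wedge e_2$ for some $a\in\FF_p$. In $H_2(B_0\times E;\ZZ)$ we have $[B]\equiv d\,[E]$ modulo $p$. Hence $a$ does not depend on the retraction, and $\pm a$ is an isomorphism invariant of $\pi_1(Y)$. The Weil pairing on $E[p]$ is the exponential of the intersection form. So if the Weil pairing of $\iota(e_1)$ and $\iota(e_2)$ is $\zeta^w$, then
\[
a=\pm d/w\ne0.
\]

\emph{Conjugation.} Given $c\in\FF_p^\times$, choose $\tau\in\Aut(\CC)$ with $\tau(\zeta)=\zeta^c$. The conjugate $Y^\tau$ comes from the conjugate data by the same construction, since all the conditions imposed above are algebraic. The degree $d$ is unchanged, and $\iota^\tau(e_i^c)=\tau(\iota(e_i))$. The Weil pairing is bilinear and commutes with $\tau$, so the new exponent $w'$ satisfies $c^2w'=cw$. The invariant of $\pi_1(Y^\tau)$ is therefore $\pm ca$.

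Conjugate varieties have isomorphic algebraic fundamental groups. It follows that $|\gen(\pi_1(Y))|\ge(p-1)/2$, and $p$ was arbitrary.
\end{proof}

\section{Remaining questions}\label{sec:questions}

The results above answer Question~\ref{q:main} for towers of dimension two and for their products with curves. For other towers they leave the following open.

\begin{question}
Let $G$ be a residually finite K\"ahler group whose profinite completion is polysurface of length $r\ge3$. Is $G$ the fundamental group of a tower?
\end{question}

The first two storeys can always be built, by Theorem~\ref{D}. Adding another requires fibres of positive dimension. These are missing if $X$ is, for example, a sufficiently general ample surface in a three-dimensional tower. The hypotheses of Theorems~\ref{B} and~\ref{thm:large} exclude this situation.

\begin{remark}
It is asked in \cite[Question~8.1]{HLPSV} whether a finitely generated normal subgroup $N$ of a K\"ahler group $G$ with $b_1^{(2)}(N)>0$ is virtually a surface group. The proofs above bypass this question, but they answer it when $G$ is residually finite and $N$ is a finitely presented fibre group. In that case, L\"uck's approximation theorem \cite{Luck} and Lemma~\ref{lem:hodge} give the hypotheses of Theorem~\ref{thm:disc} with $\Lambda=N$.
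\end{remark}

\end{document}
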